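\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\Fraisse}{Fra\"iss\'e}
\newcommand{\res}{\upharpoonright}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\check{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\numberwithin{equation}{section}

\begin{document}

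\title[Homogeneous indecomposable continua]{Homogeneous indecomposable continua in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{54F15, 54F45, 54H15, 03C30}
\keywords{Homogeneous continuum, indecomposable continuum, projective \Fraisse{} limit, terminal subcontinuum, aposyndetic decomposition}

\begin{abstract}
We use generic inverse sequences to construct homogeneous indecomposable continua of every positive dimension, finite or infinite. This gives a negative answer to Rogers's question whether all such continua are one-dimensional. In each dimension we obtain continuum many examples, and the infinite-dimensional ones contain the Hilbert cube.

We then show that no higher-dimensional example is acyclic: a homogeneous indecomposable continuum with trivial first integral \v{C}ech cohomology is tree-like and hereditarily indecomposable. The same conclusion holds for each proper terminal subcontinuum of an arbitrary homogeneous continuum. It follows that every decomposable homogeneous continuum of dimension greater than one is aposyndetic, which answers a second question of Rogers.
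\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Homogeneous continua have been a principal subject of projective \Fraisse{} theory since its beginning. Irwin and Solecki \cite{IS} obtained the pseudo-arc from a generic inverse sequence, and Panagiotopoulos and Solecki \cite{PS1} did the same for the Menger curve. In \cite{PS2}, the latter authors set out to take the theory past dimension one, and they built a generic model of the $n$-dimensional simplex. All these spaces were known beforehand. One would like to find out whether generic sequences also give higher-dimensional homogeneous continua of a kind not seen before, and what the limits of such constructions are.

The classical theory points to a specific kind. The pseudo-arc \cite{Bi}, the solenoids, and the solenoids of pseudo-arcs are homogeneous and \emph{indecomposable}, and they all have dimension one. Indecomposable continua also enter the structure theory of the decomposable ones. By a theorem of Jones \cite{Jo}, a decomposable homogeneous continuum that is not aposyndetic has a continuous decomposition into nondegenerate, terminal, homogeneous, indecomposable continua. Rogers proved that these pieces are cell-like \cite{R3} and that the quotient is one-dimensional \cite{R5}. He also proved that homogeneous \emph{hereditarily} indecomposable continua are tree-like \cite{R1}; the converse is due to Krupski and Prajs \cite{KP}. The following questions go back to Rogers's work from the early 1980s; see \cite{R2,R5,Pr}.
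\begin{enumerate}
\item[(Q1)] Is every nondegenerate homogeneous indecomposable continuum one-dimensional?
\item[(Q2)] Is every decomposable homogeneous continuum of dimension greater than one aposyndetic? Are the pieces of Jones's decomposition always tree-like and hereditarily indecomposable?
\end{enumerate}

The purpose of this paper is to settle both questions, which, as far as we know, have remained open. The answer to (Q1) is negative. A generic sequence of manifolds yields a homogeneous continuum with a handle in every open set, and a generic tower of finite covers over it is homogeneous and indecomposable. The answer to (Q2) is positive. The reason is that the first cohomology, on which our examples are built, cannot be dispensed with.

\subsection{An outline of results}

The terminology is recalled in Section~\ref{Su:review}. Our first theorem answers (Q1).

\begin{theorem}\label{T:exist}
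For each $n\in\{1,2,\dots,\infty\}$, there are $2^{\aleph_0}$ pairwise non-homeomorphic homogeneous indecomposable continua of dimension $n$. They can be chosen to contain every finite tree if $n=1$, and to contain the Hilbert cube if $n=\infty$.
\end{theorem}

In particular, every compact metric space embeds in a homogeneous indecomposable continuum. Also, a homogeneous indecomposable curve that contains an arc need not be a solenoid.

The construction has several predecessors. Homogeneous inverse limits of covering maps were studied by McCord \cite{Mc}, and Case \cite{Ca} found a homogeneous curve of this type over the Menger curve; his curve is decomposable. Our base spaces are versions of Jakobsche's homogeneous inverse limits of connected sums \cite{Ja}. We build them by the method of generic sequences, as in \cite{IS,PS2}, in the approximate form developed in \cite{BK}. The new point is that a tower which unwinds the handles of \emph{all} its own levels is both canonical enough to be homogeneous and large enough to be indecomposable.

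Our second theorem shows that nothing similar can be done without first cohomology.

\begin{theorem}\label{T:main}
Let $X$ be a homogeneous continuum.
\begin{enumerate}
\item[(i)] Every proper terminal subcontinuum of $X$ is hereditarily indecomposable and tree-like.
\item[(ii)] If $X$ is indecomposable and $\cH^1(X;\Z)=0$, then $X$ is hereditarily indecomposable and tree-like.
\end{enumerate}
\end{theorem}

No assumption on the dimension of $X$ is made. For curves, these statements go back to \cite{R4,KP}. By (ii), every homogeneous indecomposable cell-like continuum is tree-like. Point (i) answers the second half of (Q2), and the next corollary answers the first half.

\begin{corollary}\label{C:main}
Let $X$ be a homogeneous continuum of dimension greater than one. Then $X$ has no nondegenerate proper terminal subcontinuum, and exactly one of the following holds:
\begin{enumerate}
\item[(a)] $X$ is aposyndetic;
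\item[(b)] $X$ is indecomposable and $\cH^1(X;\Z)\neq 0$.
\end{enumerate}
Both cases occur in every dimension greater than one.
\end{corollary}

The proof of Theorem~\ref{T:main} rests on the notion of a continuum {\bf guarded} by another continuum. When the guard is a point, it is an outlet point in the sense of Krupski and Prajs \cite{KP}, who found such points in tree-like continua. Allowing the guard to be a continuum lets us find guards in every dimension, by passing to a one-dimensional monotone quotient. The main step, Proposition~\ref{P:key}, uses indecomposability to shrink a guard to a point and then to produce a terminal continuum.

\subsection{Organization of the paper}

Section~\ref{S:background} contains the facts about homogeneous continua that we take from earlier work. Theorem~\ref{T:exist} is proved in Sections~\ref{S:pinch} and~\ref{S:towers}; the first of them provides the base spaces and the second one the covers. These two sections do not depend on Section~\ref{S:background}. Guarded continua are studied in Section~\ref{S:guards}. In Section~\ref{S:gaps}, we apply them to prove Theorem~\ref{T:main} and Corollary~\ref{C:main}.

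\subsection{A review of standard notions concerning continua}\label{Su:review}

Our references are \cite{Na} for continua and \cite{En} for dimension. Maps are continuous. A {\bf continuum} is a non-empty compact connected metric space. It is {\bf homogeneous} if its homeomorphism group acts transitively. It is {\bf indecomposable} if it is not the union of two proper subcontinua or, equivalently, if each proper subcontinuum has empty interior. It is {\bf hereditarily indecomposable} if all its subcontinua are indecomposable. It is {\bf aposyndetic} if, for all $x\neq y$, some subcontinuum contains $x$ in its interior and misses $y$. A subcontinuum $T$ of $X$ is {\bf terminal} if every subcontinuum of $X$ that meets $T$ either contains $T$ or is contained in $T$. We count $X$ and the singletons as terminal.

Subcontinua converge in the sense of the Hausdorff metric, in which they form a compact space. The union of a continuum of subcontinua is a continuum. A {\bf Whitney map} is a continuous real function $\mu$ on the space of subcontinua with $\mu(A)<\mu(B)$ whenever $A\subsetneq B$; such maps always exist. We make frequent use of two classical facts.
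\begin{enumerate}
\item[---] ({\bf cut wire}) If no component of a compact metric space meets both of the closed sets $A$ and $B$, then some clopen set contains $A$ and misses $B$.
\item[---] ({\bf boundary bumping}) Each component of a proper closed subset $F$ of a continuum meets the boundary of $F$.
\end{enumerate}

A surjection between compact spaces is {\bf monotone} if its fibers are connected; preimages of connected sets are then connected. A {\bf graph} is a finite connected complex of dimension at most one. A map is {\bf essential} if it is not null-homotopic. We call a compact space {\bf graph-trivial} if it has no essential map to a graph. For a continuum, this means that every map to a graph lifts to the universal covering tree. A continuum is {\bf tree-like} if it has maps onto finite trees with arbitrarily small fibers.

Two observations follow directly. A monotone image of a graph-trivial continuum is graph-trivial, since a lift is constant on each connected set on which the lifted map is constant. A graph-trivial continuum of dimension at most one is tree-like, since it has maps to graphs with arbitrarily small fibers, and these can be lifted.

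\section{Background on homogeneous continua}\label{S:background}

Throughout this section, $X$ is a homogeneous continuum. The lemmas below are essentially known. We give proofs because we need them in a form that differs somewhat from the published ones.

\subsection{The theorem of Effros}

For $h\in\Homeo(X)$, put $\|h\|=\sup_x d(h(x),x)$, and note that $\|h^{-1}\|=\|h\|$.

\begin{theorem}[Effros \cite{Ef}]\label{T:Effros}
For each $\epsilon>0$ there is $\delta>0$ such that, if $d(x,y)<\delta$, then $h(x)=y$ for some $h\in\Homeo(X)$ with $\|h\|<\epsilon$.
\end{theorem}

Thus, if $x_k\to x$, there are homeomorphisms $h_k\to\id$ with $h_k(x)=x_k$. Also, an open subgroup of $\Homeo(X)$ has open orbits, so it is transitive.

\subsection{Terminal subcontinua}

Let $\cT$ be the set of all terminal subcontinua of $X$. Any two members of $\cT$ that meet are nested.

\begin{lemma}\label{L:closed}
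The set $\cT$ is compact.
\end{lemma}

\begin{proof}
Let $T_k\in\cT$ converge to $T$, and let $L$ be a continuum that meets $T$ and is not contained in $T$. Choose $h_k\to\id$ so that $h_k(L)$ meets $T_k$. For large $k$ we have $h_k(L)\not\subseteq T_k$, hence $T_k\subseteq h_k(L)$. So $T\subseteq L$.
\end{proof}

The first part of the next lemma is a version of Rogers's theorem on cell-like decompositions \cite{R3}. For the second part, compare \cite{Jo,MT}.

\begin{lemma}\label{L:terminal}
Let $T\in\cT$ with $T\neq X$. Then
\begin{enumerate}
\item[(i)] $T$ is graph-trivial;
\item[(ii)] $T$ is indecomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We begin with an extension property.

\begin{claim}
Let $A\in\cT$, let $B$ be a closed set disjoint from $A$, and let $f$ be a map from $A$ to a graph $\Gamma$. There is $F\colon X\to\Gamma$ that is constant on $B$ and such that $F\res A$ is homotopic to $f$.
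\end{claim}

\noindent{\em Proof of Claim.}
Extend $f$ over a closed neighborhood $W$ of $A$ that misses $B$, and fix $a\in A$. After composing with a self-map of $\Gamma$ homotopic to the identity, we can assume that $f$ has a constant value $\gamma$ on $\overline D$, where $D$ is an open neighborhood of $a$ with $\overline D\subseteq\mathrm{int}\,W$. Since $A$ is terminal, no continuum in $W\setminus D$ meets both $A$ and the boundary of $W$. So there is a set $P$, clopen in $W\setminus D$, that contains $A\setminus D$ and misses the boundary of $W$. Let $F$ be equal to $f$ on $P$ and to $\gamma$ elsewhere. This map is continuous, and the claim follows.

\smallskip

Suppose $T$ is not graph-trivial. By the claim, some $F\colon X\to\Gamma$ is essential on $T$. The subcontinua on which $F$ is essential form a closed set. So there is $A\subseteq T$ that is minimal, under inclusion, among the members of $\cT$ on which $F$ is essential. The homeomorphisms $h$ with $F\circ h$ homotopic to $F$ form an open subgroup $G_F$. For $h\in G_F$, the continuum $h(A)$ is minimal in the same sense as $A$. Hence any two such continua are equal or disjoint. As $G_F$ is transitive and $A\neq X$, one of them, say $B$, is disjoint from $A$.

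By the claim, there is $F'\colon X\to\Gamma$ that is essential on $A$ and constant on $B$. The group $G_F\cap G_{F'}$ is open, so it has an element $h$ that sends a point of $A$ into $B$. Then $h(A)=B$. So $F'\circ h$ is constant on $A$ and homotopic to $F'$, a contradiction.

(ii) Suppose $T=A\cup B$ for proper subcontinua $A$ and $B$. Fix $a\in A\setminus B$, $b\in B\setminus A$, and $\epsilon>0$ with $2\epsilon<\min(d(a,B),d(b,A))$.

Let $\|h\|<2\epsilon$. If $h(T)\subseteq T$, then $h(a)\in A\setminus B$ and $h(b)\in B\setminus A$, so the terminal continuum $h(T)$ contains $A$ and $B$, and $h(T)=T$. The same applies to $h^{-1}$. Thus, if $h(T)$ meets $T$, then $h(T)=T$ and $h(a)\in A$. With $U=\{h\colon\|h\|<\epsilon\}$, we obtain, for $h,h'\in U$,
\begin{equation}\label{E:copies}
h(T)\cap h'(T)\neq\emptyset\;\Longrightarrow\; h(T)=h'(T)\ \hbox{ and }\ h(A)\cap h'(A)\neq\emptyset .
\end{equation}

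The sets $h(T)$, $h\in U$, cover a neighborhood of $T$. Choose a continuum $L\supsetneq T$ inside this neighborhood. For $z\in L$, the set
\[
S_z=\bigcup\{h(A)\colon h\in U,\ z\in h(T)\}
\]
is non-empty, and it is connected by \eqref{E:copies}. Let $S$ be the closure of $\bigcup_{z\in L}S_z$. By Theorem~\ref{T:Effros}, if $z_k\to z$ in $L$, then each point of $S_z$ is a limit of points of $S_{z_k}$. Therefore, a partition of $S$ into two non-empty clopen sets would induce such a partition of $L$. So $S$ is a continuum. It contains $A$ and misses $b$. It is not contained in $T$, because $S_z\cap T=\emptyset$ for $z\in L\setminus T$. This contradicts $T\in\cT$.
\end{proof}

\subsection{Maps to graphs}

The following lemma and its proof by means of ends are adapted from Rogers \cite{R4}.

\begin{lemma}\label{L:ends}
If $\cH^1(X;\Z)=0$, then $X$ is graph-trivial.
\end{lemma}

\begin{proof}
Let $f\colon X\to\Gamma$ be a map to a graph. Let $\widetilde\Gamma$ be the universal cover, with the free deck group $G$. Let $\widetilde X\to X$ be the induced principal $G$-bundle and $\widetilde f\colon\widetilde X\to\widetilde\Gamma$ the induced map, which is proper. Fix $z\in\widetilde X$ and let $Z$ be its component.

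Assume first that $Z$ is compact. Since $G$ is torsion-free and acts properly, $Z$ is disjoint from its other translates. The same then holds for some compact open neighborhood of $Z$. This neighborhood projects homeomorphically onto a clopen subset of $X$, that is, onto $X$. So $f$ lifts to $\widetilde\Gamma$, as required.

We show that the other case is impossible. For $w\in\widetilde X$, let $E(w)$ be the set of ends of $\widetilde\Gamma$ lying in the closure of the image of the component of $w$. A homeomorphism of $X$ close to the identity has a lift close to the identity, and this lift changes $\widetilde f$ by a bounded amount. So, by Theorem~\ref{T:Effros}, $E$ is locally constant. Let $C=\{w\colon E(w)=E(z)\}$, and let $H\leq G$ be the stabilizer of the set $E(z)$. The set $C$ is clopen. The union of its translates is clopen and invariant, so it is $\widetilde X$. It follows that $C\to X$ is a principal $H$-bundle.

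If $Z$ is not compact, then $E(z)\neq\emptyset$ and $H$ is a non-trivial free group. Choose a homomorphism $\chi\colon H\to\Z$ and $g\in H$ with $\chi(g)=1$. As $\cH^1(X;\Z)=0$, the principal $\Z$-bundle associated with $\chi$ is trivial. So there is a map $u\colon C\to\Z$ with $u(gw)=u(w)+1$. The set $E(z)$ is closed and $g$-invariant, so it contains an end of the axis of $g$. After inverting $g$ and changing the sign of $u$, if necessary, it contains the attracting end. Fix a point $v$ on the axis. The connected set $\widetilde f(Z)$ contains $g^kv$ for all large $k$, say $g^kv=\widetilde f(z_k)$ with $z_k\in Z$. The points $g^{-k}z_k$ lie in the compact set $C\cap\widetilde f^{-1}(v)$, while $u(g^{-k}z_k)=u(z)-k$. This is a contradiction.
\end{proof}

\section{The projective \Fraisse{} category of pinches}\label{S:pinch}

In this section, we produce the base spaces for our examples. We regard $S^1$ as the unit circle in $\mathbb C$.

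\begin{definition}\label{D:handles}
A continuum $Y$ has {\bf dense handles} if, for each non-empty open $U\subseteq Y$, there are a map $\varphi\colon Y\to S^1$ and a continuum $D\subseteq U$ such that
\begin{enumerate}
\item[---] $\varphi=1$ outside a compact subset of $U$;
\item[---] for each prime $p$, the map $\varphi\res D$ has no continuous $p$-th root.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:base}
For each $n\in\{1,2,\dots,\infty\}$, there is a homogeneous continuum $Y$ with dense handles such that $\dim Y\leq n$ and
\begin{enumerate}
\item[(i)] $Y$ contains every finite tree, if $n=1$;
\item[(ii)] $\cH^n(Y;\Q)\neq0$, if $1<n<\infty$;
\item[(iii)] $Y$ contains the Hilbert cube $Q$, if $n=\infty$.
\end{enumerate}
\end{theorem}

The case $n=1$ will be classical, so fix $n\geq2$. By a {\bf manifold} we mean a closed connected orientable $n$-manifold if $n<\infty$, and a compact connected $Q$-manifold if $n=\infty$. We use two standard properties; see \cite{Ch} for $n=\infty$.
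\begin{enumerate}
\item[(M1)] For each connected open subset $V$ of a manifold, the homeomorphisms supported in $V$ act transitively on $V$.
\item[(M2)] Each point is the vertex of arbitrarily small neighborhoods that are open cones over $\Sigma$, where $\Sigma=S^{n-1}$ if $n<\infty$ and $\Sigma=Q$ if $n=\infty$.
\end{enumerate}

A {\bf pinch} is a monotone surjection $f\colon A\to M$ between manifolds for which the set $\Sing(f)\subseteq M$ of points with nondegenerate fiber is finite. A pinch is a homeomorphism over $M\setminus\Sing(f)$. Pinches form a category that contains all homeomorphisms.

Let $z\in M$. Using (M2), remove a small open cone at $z$ from $M$ and a small open cone from $S^1\times\Sigma$, and glue the two remaining parts along their collared copies of $\Sigma$. We get a manifold $M'$. Collapsing the second part to a point gives a pinch $q\colon M'\to M$ with $\Sing(q)=\{z\}$, which we call a {\bf handle at $z$}. The projection $S^1\times\Sigma\to S^1$ can be deformed to be $1$ on the closure of the removed cone. So there is a map $M'\to S^1$ that is $1$ outside $q^{-1}(z)$ and has degree one on a circle in $q^{-1}(z)$.

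\begin{lemma}\label{L:amalg}
Let $f\colon A\to M$ and $g\colon B\to M$ be pinches with $\Sing(f)\cap\Sing(g)=\emptyset$. Then the fiber product $C$ of $f$ and $g$ is a manifold, and its two projections are pinches. The singular set of $C\to B$ is $g^{-1}(\Sing(f))$.
\end{lemma}

\begin{proof}
The fibers of the two projections are copies of the fibers of $f$ and $g$. So the projections are monotone, $C$ is connected, and the singular sets are the finite sets $g^{-1}(\Sing(f))$ and $f^{-1}(\Sing(g))$. The parts of $C$ over $M\setminus\Sing(f)$ and over $M\setminus\Sing(g)$ are homeomorphic to open subsets of $B$ and $A$, and they cover $C$. If $n<\infty$, their intersection is connected, so $C$ is orientable.
\end{proof}

For an inverse sequence $(Y_i)$ with limit $Y$, we write $p^j_i\colon Y_j\to Y_i$ for the bonding maps and $p_i\colon Y\to Y_i$ for the projections.

\begin{lemma}\label{L:generic}
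Let $E$ be a closed nowhere dense subset of a manifold $Y_0$. There is an inverse sequence $(Y_i)$ of manifolds and pinches with the following properties.
\begin{enumerate}
\item[(i)] For each pinch $f\colon Y_k\to Y_i$, each $\epsilon>0$, and all large $j$, there is a pinch $g\colon Y_j\to Y_k$ with $d(f\circ g,p^j_i)<\epsilon$.
\item[(ii)] For each non-empty open $V\subseteq Y_i$, there is $j\geq i$ such that $p^{j+1}_j$ is a handle at a point of $(p^j_i)^{-1}(V)$.
\item[(iii)] $\Sing(p^j_0)\cap E=\emptyset$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), it suffices to find one $j$, and to treat rational $\epsilon$ and a countable dense set of pinches $Y_k\to Y_i$. In (ii), it suffices to treat a countable base of $Y_i$. So each new term creates countably many tasks, and we arrange the recursion so that each task is eventually dealt with. Suppose that $Y_0,\dots,Y_j$ are defined and satisfy (iii). Then $(p^i_0)^{-1}(E)$ is nowhere dense in $Y_i$ for $i\leq j$.

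For a task of type (ii), we add a handle at a point of $(p^j_i)^{-1}(V)\setminus(p^j_0)^{-1}(E)$. For a task of type (i), we use (M1) to find a homeomorphism $e$ of $Y_i$ with $\|e\|<\epsilon$ that moves $\Sing(f)$ off the nowhere dense set $\Sing(p^j_i)\cup(p^i_0)^{-1}(E)$. We let $Y_{j+1}$ be the fiber product of $e\circ f$ and $p^j_i$. By Lemma~\ref{L:amalg}, the task is fulfilled and (iii) is preserved.
\end{proof}

\begin{lemma}\label{L:homog}
The limit $Y$ of a sequence as in Lemma~\ref{L:generic} is homogeneous.
\end{lemma}

\begin{proof}
We first add base points to Lemma~\ref{L:generic}(i).

\begin{claim}
Let $x\in Y$, let $f\colon Y_k\to Y_i$ be a pinch, and let $f(z)=p_i(x)$. For each $\epsilon>0$ and all large $j$, there is a pinch $g\colon Y_j\to Y_k$ with $d(f\circ g,p^j_i)<\epsilon$ and $g(p_j(x))=z$.
\end{claim}

\noindent{\em Proof of Claim.}
Let $V$ be a connected open neighborhood of $p_i(x)$ of diameter less than $\epsilon/2$. Choose a pinch $g'$ so that $d(f\circ g',p^j_i)<\epsilon/2$ and $f(g'(p_j(x)))\in V$. The set $f^{-1}(V)$ is open and connected. So some homeomorphism $e$ supported in it sends $g'(p_j(x))$ to $z$. Take $g=e\circ g'$. The claim is proved.

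\smallskip

Let $x,y\in Y$. Put $z_m=x$ for even $m$ and $z_m=y$ for odd $m$. We define indices $i_m$, with $i_{m+2}>i_m$, and pinches $g_m\colon A_{m+1}\to A_m$, where $A_m=Y_{i_m}$. Write $\pi_m\colon Y\to A_m$ for the projection and $q_m\colon A_{m+2}\to A_m$ for the bonding map. We require that
\begin{equation}\label{E:zigzag}
g_m(\pi_{m+1}(z_{m+1}))=\pi_m(z_m)\quad\hbox{and}\quad d(g_m\circ g_{m+1},q_m)<\epsilon_m .
\end{equation}
Here $\epsilon_m$ is so small that each of the finitely many compositions $A_m\to A_l$, $l\leq m$, of the maps $g_k$ and $q_k$ sends $\epsilon_m$-close points to $2^{-m}$-close points. We start with $i_0=i_1=0$ and a homeomorphism $g_0$. The claim gives $i_{m+2}$ and $g_{m+1}$ from $g_m$.

What remains is the usual argument for almost commuting diagrams \cite{Mi}. For $m\geq l$ of the same parity, let $c^m_l\colon A_m\to A_l$ be the bonding map. By \eqref{E:zigzag}, the maps $c^m_l\circ g_m\circ\pi_{m+1}$ for $m$ and for $m+2$ differ by at most $2^{-m}+2^{-m-1}$. So they converge uniformly to a map $Y\to A_l$. The limits for even $l$ define a map $u\colon Y\to Y$ with $u(y)=x$, and those for odd $l$ define a map $v\colon Y\to Y$. For even $l\leq m$, the same estimates show that $c^m_l\circ g_m\circ\pi_{m+1}\circ v$ is within $2^{-m}$ of $c^m_l\circ g_m\circ g_{m+1}\circ\pi_{m+2}$, which is within $2^{-m}$ of $\pi_l$. Hence $u\circ v=\id$. Likewise, $v\circ u=\id$.
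\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:base}]
For $n=1$, let $Y$ be the Menger curve. It is homogeneous by \cite{An} and contains every finite tree. Each non-empty open set $U\subseteq Y$ contains a circle $D$. Since $\dim Y=1$, maps from closed subsets of $Y$ to $S^1$ extend over $Y$. So there is $\varphi\colon Y\to S^1$ that is a homeomorphism on $D$ and is $1$ outside a compact subset of $U$.

For $n\geq2$, let $Y$ be the limit of a sequence from Lemma~\ref{L:generic}. If $n<\infty$, we take $Y_0=S^n$ and $E=\emptyset$. Then $\dim Y\leq n$, and $\cH^n(Y;\Q)\neq0$ because pinches have degree $\pm1$. If $n=\infty$, we take $Y_0=Q$ and let $E$ be a face of $Q$. By Lemma~\ref{L:generic}(iii), the Hilbert cube $E$ embeds in $Y$. In both cases, $Y$ is homogeneous by Lemma~\ref{L:homog}.

Let $U\subseteq Y$ be non-empty and open. By Lemma~\ref{L:generic}(ii), there are $j$ and $z\in Y_j$ such that $p_j^{-1}(z)\subseteq U$ and $p^{j+1}_j$ is a handle at $z$. Let $\varphi'\colon Y_{j+1}\to S^1$ and the circle $D'$ be the ones that come with this handle. Put $\varphi=\varphi'\circ p_{j+1}$ and $D=p_{j+1}^{-1}(D')$. The projection $p_{j+1}$ is monotone, so $D$ is a continuum. A continuous $p$-th root of $\varphi\res D$ would be constant on the fibers of $p_{j+1}$. It would thus give a root of $\varphi'\res D'$, which is impossible for a map of degree one.
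\end{proof}

\section{Generic towers of covers}\label{S:towers}

\subsection{Towers---definition and main properties}

Fix a non-empty set $\Pi$ of primes and a continuum $Y$. Recall that principal $\Z/p$-bundles over a compact metric space $B$ are classified by the countable group $\cH^1(B;\Z/p)$. Over a continuum, such a bundle is either trivial or connected. Indeed, the translates of a minimal non-empty clopen subset partition the total space, and $p$ is prime.

A {\bf $\Pi$-tower over $Y$} is an inverse sequence $(X_i)$ of continua with $X_0=Y$ in which each bonding map is a homeomorphism or a principal $\Z/p$-bundle with $p\in\Pi$. It is {\bf generic} if, for all $i$ and $p\in\Pi$, each principal $\Z/p$-bundle over $X_i$ becomes trivial over some $X_j$. The limit $X$ of a generic tower satisfies
\begin{equation}\label{E:vanish}
\cH^1(X;\Z/p)=0\quad\hbox{for all }p\in\Pi .
\end{equation}
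Generic towers exist. Each level carries only countably many bundles, and a non-trivial bundle becomes trivial over its own total space, which is connected.

\begin{theorem}\label{T:tower}
Let $X$ be the limit of a generic $\Pi$-tower over $Y$.
\begin{enumerate}
\item[(i)] If $Y$ is homogeneous, then so is $X$.
\item[(ii)] If $Y$ has dense handles, then $X$ is indecomposable.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p_i\colon X\to X_i$ be the projections.

(i) Let $f\colon X\to Y$ be a map, and let $x,x'\in X$ satisfy $f(x)=p_0(x')$. Then there is a unique map $\widetilde f\colon X\to X$ with $p_0\circ\widetilde f=f$ and $\widetilde f(x)=x'$. To see this, suppose that $f$ has been lifted to $X_i$. The pullback of $X_{i+1}\to X_i$ to $X$ is trivial by \eqref{E:vanish}. So there is a further lift to $X_{i+1}$ that sends $x$ to $p_{i+1}(x')$, and it is unique as $X$ is connected.

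Given arbitrary $x,x'\in X$, choose $h\in\Homeo(Y)$ with $h(p_0(x))=p_0(x')$. Lift $h\circ p_0$ to a map $u$ with $u(x)=x'$, and lift $h^{-1}\circ p_0$ to a map $v$ with $v(x')=x$. Each of $u\circ v$ and $v\circ u$ lifts $p_0$ and has a fixed point. By uniqueness, both are the identity.

(ii) Suppose that $K$ is a proper subcontinuum of $X$ with non-empty interior. There are $i$, a point $y\in X_i$, and a non-empty open set $U'\subseteq X_i$ with
\begin{equation}\label{E:K}
p_i^{-1}(y)\subseteq K\quad\hbox{and}\quad p_i(K)\cap U'=\emptyset .
\end{equation}
We can assume that $U'$ projects homeomorphically onto an open set $U\subseteq Y$. Take $\varphi$ for $U$ as in Definition~\ref{D:handles}. Copy it to $U'$ and extend it by $1$ to get a map $\varphi'\colon X_i\to S^1$. Fix $p\in\Pi$ and let
\[
B=\{(z,w)\in X_i\times S^1\colon w^p=\varphi'(z)\}.
\]
This principal $\Z/p$-bundle over $X_i$ has no section over the copy of $D$ in $U'$. So $B$ is connected. By genericity, for some $j$, there is a map $X_j\to B$ over $X_i$. It is a local homeomorphism, so its image is clopen, and it is onto. Hence we have a surjection $X\to B$ over $X_i$.

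By \eqref{E:K}, the image of $K$ in $B$ lies in $(X_i\setminus U')\times\{w\colon w^p=1\}$ and contains all $p$ points over $y$. Such a set is not connected, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:exist}}

\begin{proof}[Proof of Theorem~\ref{T:exist}]
Let $Y$ be given by Theorem~\ref{T:base}. For each non-empty set of primes $\Pi$, let $X_\Pi$ be the limit of a generic $\Pi$-tower over $Y$. It is homogeneous and indecomposable by Theorem~\ref{T:tower}. Each level of the tower is locally homeomorphic to $Y$, so $\dim X_\Pi\leq n$.

An embedded tree or Hilbert cube lifts through the tower. This settles the dimension and the assertions on embeddings for $n=1$ and $n=\infty$. By the transfer homomorphism, a cover of degree $k$ induces an injection on \v{C}ech cohomology with coefficients in any field in which $k$ is invertible. So, for $1<n<\infty$, we get $\cH^n(X_\Pi;\Q)\neq0$ and $\dim X_\Pi=n$.

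Since $Y$ has dense handles, $\cH^1(Y;\Z/p)\neq0$ for every prime $p$. By transfer again, $\cH^1(X_\Pi;\Z/p)\neq0$ for $p\notin\Pi$. Together with \eqref{E:vanish}, this shows that $X_\Pi$ determines $\Pi$.
\end{proof}

\section{Results on guarded continua}\label{S:guards}

\subsection{Guards and their limits}

\begin{definition}
Let $K$ be a subcontinuum of a continuum $Y$. A set $N\subseteq Y$ {\bf guards} $K$ if each subcontinuum of $Y$ that meets $K$ and misses $N$ is contained in $K$.
\end{definition}

For example, an open set guards each component of its complement, and the boundary of a closed set guards each component of that set.

\begin{lemma}\label{L:limit}
Let $K_k\to K$ be subcontinua of $Y$, and let $N_k$ guard $K_k$. Let $N$ be a closed set each of whose neighborhoods contains all but finitely many $N_k$.
\begin{enumerate}
\item[(i)] Let $L$ be a continuum that misses $N$, and let $h_k\to\id$ be homeomorphisms such that $h_k(L)$ meets $K_k$ for large $k$. Then $h_k(L)\subseteq K_k$ for large $k$, and $L\subseteq K$.
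\item[(ii)] If $Y$ is homogeneous, then $N$ guards $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the continuum $h_k(L)$ misses $N_k$ for large $k$. Point (ii) follows from (i) and Theorem~\ref{T:Effros}.
\end{proof}

\subsection{From guards to terminal continua}

The next proposition is where indecomposability is used.

\begin{proposition}\label{P:key}
Let $T$ be an indecomposable terminal subcontinuum of a homogeneous continuum $X$. Let $K$ and $N$ be subcontinua of $T$ such that $N$ guards $K$ in $X$. For each $x\in K\setminus N$, there is a terminal subcontinuum $K'$ of $X$ with
\begin{equation}\label{E:Kprime}
x\in K'\subseteq K\quad\hbox{and}\quad K'\cap N\neq\emptyset .
\end{equation}
\end{proposition}

It will follow from two applications of a weaker statement.

\begin{lemma}\label{L:point}
Under the same assumptions, there is a continuum $K'$ that satisfies \eqref{E:Kprime} and is guarded by $\{x\}$.
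\end{lemma}

\begin{proof}
Fix $\rho>0$ with $3\rho<d(x,N)$. Choose $\delta<\rho$ as in Theorem~\ref{T:Effros} for $\epsilon=\rho$. Let $B$ be the open $\delta$-ball about $x$ in $X$, and let
\[
W=\{t\in T\colon d(t,N)<\rho\}.
\]
The set $\overline W$ lies in $T\setminus B$ and has non-empty interior in $T$. Since $T$ is indecomposable, $\overline W$ is not contained in one component of $T\setminus B$. So $T\setminus B$ is the union of disjoint closed sets $P_0$ and $P_1$, both of which meet $\overline W$.

Some component $C$ of $T\setminus W$ meets both $P_0\cap\overline W$ and $P_1\cap\overline W$. Otherwise, by the cut wire theorem, $T\setminus W$ is the union of disjoint closed sets $R_0$ and $R_1$ with $(P_i\cap\overline W)\setminus W\subseteq R_i$. The two sets $(P_i\cap\overline W)\cup R_i$ then disconnect $T$.

Fix such a $C$ and points $a_i\in C\cap P_i\cap\overline W$. Let $A_i$ be the component of $X\setminus B$ that contains $a_i$. It meets $T$ and misses $x\in T$. As $T$ is terminal, $A_i\subseteq T$, and so $A_i\subseteq P_i$. In particular, $A_0\neq A_1$. It follows that $C$ contains a point $y\in B$. Choose a homeomorphism $h$ with $h(y)=x$ and $\|h\|<\rho$.

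Since $d(C,N)\geq\rho$, the continuum $h(C)$ misses $N$. It contains $x\in K$, so $h(C)\subseteq K$. Thus both $h(A_0)$ and $h(A_1)$ meet $K$. The continuum $h^{-1}(N)$ misses $B$, so it meets at most one of the components $A_0$ and $A_1$. Let $A$ be one that it misses. Then $h(A)$ meets $K$ and misses $N$, and therefore
\[
h(A)\subseteq K .
\]

The continuum $h(A)$ is guarded by $h(B)$, which lies within $2\rho$ of $x$. By boundary bumping, $h(A)$ has a point within $2\rho$ of $x$. As $A$ meets $\overline W$, it also has a point within $2\rho$ of $N$. Let $\rho$ tend to $0$ along a sequence for which the continua $h(A)$ converge. Their limit $K'$ satisfies \eqref{E:Kprime}, and it is guarded by $\{x\}$ by Lemma~\ref{L:limit}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
Let $K'$ be as in Lemma~\ref{L:point}. Let $L$ be a continuum that meets $K'$ and is not contained in $K'$. Then $x\in L$. Take any $y\in K'\setminus\{x\}$, and apply Lemma~\ref{L:point} to $K'$, the guard $\{x\}$, and the point $y$. We get a continuum $K''\subseteq K'$ that contains $x$ and is guarded by $\{y\}$. Now $L$ meets $K''$ and is not contained in it, so $y\in L$. Thus $K'\subseteq L$, and $K'$ is terminal.
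\end{proof}

\subsection{Existence of guards}

We now find guards in graph-trivial continua. In case (a) below, the choice of an extreme branch of a tree follows the idea of \cite{KP}. Case (b) allows homogeneity to fail at one point.

\begin{proposition}\label{P:tree}
Let $Y$ be a nondegenerate graph-trivial continuum and let $o\in Y$. Assume one of the following:
\begin{enumerate}
\item[(a)] $Y$ is homogeneous;
\item[(b)] whenever $z_k\to z\neq o$, there are homeomorphisms $h_k\to\id$ of $Y$ such that $h_k(o)=o$ and $h_k(z)=z_k$ for large $k$.
\end{enumerate}
Then there are subcontinua $K\neq Y$ and $N$ such that $N$ guards $K$ and $K\not\subseteq N$. In case {\rm(b)}, we can also ensure that $o\notin K\cup N$.
\end{proposition}

\begin{proof}
Let $r(y)=d(y,o)$. Let $m\colon Y\to G$ be the quotient map that collapses each component of each level set of $r$. By the monotone-light factorization theorem, $G$ is a continuum and $r=\bar r\circ m$, where $\bar r\colon G\to\mathbb R$ has zero-dimensional fibers. So $G$ is nondegenerate, and $\dim G\leq1$ by Hurewicz's theorem on maps that lower dimension. As a monotone image of $Y$, it is graph-trivial. Hence $G$ is tree-like.

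For each $k$, choose a map $f_k$ from $G$ onto a finite tree $D_k$, subdivided so that the preimage of each closed edge has diameter less than $1/k$. We make $f_k(m(o))$ a vertex and regard it as the root. For $v\in D_k$, let $D_k(v)$ be the closed set of points whose arc to the root contains $v$. Put
\[
F_k(v)=(f_k\circ m)^{-1}(D_k(v))\quad\hbox{and}\quad N_k(v)=(f_k\circ m)^{-1}(v).
\]
The set $N_k(v)$ contains the boundary of $F_k(v)$, so it guards each component of $F_k(v)$.

In each case, we will choose points $v_k\in D_k$ and components $K_k$ of $F_k(v_k)$. After passing to a subsequence, $K_k$ converges to a continuum $K$, and $f_k^{-1}(v_k)$ converges to a point $p\in G$. We let $N=m^{-1}(p)$. This is a continuum, and Lemma~\ref{L:limit} applies to $K_k$, $N_k(v_k)$, and $N$.

Assume (a). Let $c=\diam(G)/5$. Call a vertex $v$ large if $f_k^{-1}(D_k(v))$ has a point at distance at least $c$ from $f_k^{-1}(v)$. For large $k$, the root is large. Choose a large vertex $v_k$ with no large child. Then $f_k^{-1}(D_k(v_k))$ lies within $c+1/k$ of $f_k^{-1}(v_k)$. Let $K_k$ be a component of $F_k(v_k)$ whose image in $G$ has a point at distance at least $c$ from $f_k^{-1}(v_k)$. Then $m(K)$ lies in the closed $c$-ball about $p$, and $m(K)\neq\{p\}$. So $K\neq Y$ and $K\not\subseteq N$. By Lemma~\ref{L:limit}(ii), $N$ guards $K$.

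Assume (b). Fix $z\neq o$ and let $c=r(z)/2$. Consider the arc from the root to $f_k(m(z))$. It is covered by two non-empty closed sets: the points whose fiber under $f_k$ meets $\{\bar r\leq c\}$, and those whose fiber meets $\{\bar r\geq c\}$. Let $v_k$ lie in both, and let $K_k$ be the component of $F_k(v_k)$ that contains $z$. Then $\bar r(p)=c$, so $z\in K\setminus N$ and $o\notin N$. For large $k$, the point $v_k$ is not the root, so $o\notin K_k$.

Let $L$ be a continuum that misses $N$ and meets $K\setminus\{o\}$. By (b) and Lemma~\ref{L:limit}(i), we have $L\subseteq K$, and $h_k(L)\subseteq K_k$ for large $k$, where $h_k$ fixes $o$. In particular, $o\notin L$. If $o$ belonged to $K$, boundary bumping would give a nondegenerate continuum $L\subseteq K\setminus N$ containing $o$, which we have just excluded. So $o\notin K$, and $N$ guards $K$.
\end{proof}

\section{Gaps and the structure of terminal subcontinua}\label{S:gaps}

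In this section, $X$ is a homogeneous continuum, $\cT$ is the compact set of its terminal subcontinua, and $\mu$ is a Whitney map.

\subsection{Gaps---definition and main properties}

A {\bf gap} is a pair $(S,T)$ of members of $\cT$ such that $S\subsetneq T$ and no member of $\cT$ lies strictly between them. We call $S$ the {\bf bottom} and $T$ the {\bf top} of the gap. Theorem~\ref{T:main} will be deduced from the following result.

\begin{theorem}\label{T:nogap}
If $T\in\cT$ is indecomposable and graph-trivial, then $T$ is not the top of a gap.
\end{theorem}

The plan is to collapse the bottoms of all gaps with top $T$, find a guard in the resulting space, and get from Proposition~\ref{P:key} a terminal continuum inside a gap. The difficulty is that these bottoms need not form a continuous decomposition of $T$.

Let $\cG\subseteq\cT\times\cT$ consist of all gaps and all pairs $(T,T)$. The group $\Homeo(X)$ acts on $\cG$. For $T\in\cT$, put
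\[
\cZ(T)=\{S\colon (S,T)\hbox{ is a gap}\}\quad\hbox{and}\quad\cZ^+(T)=\cZ(T)\cup\{T\}.
\]
We identify $\cZ^+(T)$ with the fiber of $\cG$ over the top $T$. The members of $\cZ(T)$ are pairwise disjoint. If $y$ lies in one of them, we denote that member by $\sigma_T(y)$.

\begin{lemma}\label{L:gaps}
\begin{enumerate}
\item[(i)] $\cG$ is compact; hence so is each $\cZ^+(T)$.
\item[(ii)] If gaps $(S_k,T_k)$ converge to a gap $(S,T)$, then there are homeomorphisms $h_k\to\id$ with $h_k(S)=S_k$ and $h_k(T)=T_k$ for large $k$.
\item[(iii)] If a continuum $L\subsetneq T$ meets a member of $\cZ(T)$, then $\sigma_T$ is defined and continuous on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let gaps $(S_k,T_k)$ converge to a pair $(S,T)$ with $S\neq T$. Choose $y\in S$ and $h_k\to\id$ with $h_k(y)\in S_k$. The members of $\cT$ that contain $h_k(y)$ form a chain, ordered by $\mu$.

If $R\in\cT$ were strictly between $S$ and $T$, then $h_k(R)$ would be strictly between $S_k$ and $T_k$ for large $k$. This proves (i). For large $k$, the gaps $(h_k(S),h_k(T))$ and $(S_k,T_k)$ lie in the same chain, and the open intervals of values of $\mu$ that they span overlap. So they are equal, which proves (ii).

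For (iii), let $L$ meet $S\in\cZ(T)$. The case $L\subseteq S$ is clear, so assume that $S\subsetneq L$. If $R\in\cT$ meets $L$ and $R\subsetneq T$, then $R$ cannot contain $L$, so $R\subseteq L$. For $y\in L$, the members of $\cT$ that contain $y$ and lie in $L$ form a non-empty compact chain. By the preceding sentence, its largest element is in $\cZ(T)$. So $\sigma_T$ is defined on $L$. Its graph is the closed set $\{(y,R)\colon y\in R\in\cZ^+(T),\ R\subseteq L\}$.
\end{proof}

We say that $T$ is {\bf tiled} if it is the union of a compact subset of $\cZ(T)$. That subset is then all of $\cZ(T)$, and $\sigma_T\colon T\to\cZ(T)$ is a monotone map, since it has closed graph.

\subsection{Tops that are not tiled}

\begin{proposition}\label{P:untiled}
Let $T$ be the top of a gap. If $T$ is graph-trivial and not tiled, then $\cZ^+(T)$ is a graph-trivial continuum.
\end{proposition}

\begin{proof}
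Let $S\in\cZ(T)$. Choose an increasing sequence of proper subcontinua $L_k$ of $T$ that contain $S$ and converge to $T$. By Lemma~\ref{L:gaps}(iii), the union of the sets $\sigma_T(L_k)$ is connected. Its closure is a compact family that covers $T$. Since $T$ is not tiled, $T$ is a member of this family. It follows that $\cZ^+(T)$ is connected.

Suppose that $f\colon\cZ^+(T)\to\Gamma$ is an essential map to a graph. We will extend $f$ over $\cG$ and look at a smallest top over which the extension is essential. For $(S',T')\in\cG$, let $w(S',T')=\mu(T')-\mu(S')$. After a homotopy, $f$ has a constant value $\gamma$ near the point $T$. Fix $\eta>0$ such that $f=\gamma$ at all points of $\cZ^+(T)$ where $w\leq\eta$. Let
\[
\cC=\{w\geq\eta\}\subseteq\cG\quad\hbox{and}\quad\cC_T=\cC\cap\cZ^+(T).
\]
These are compact sets of gaps.

\begin{claim}
$\cC_T$ is a union of components of $\cC$.
\end{claim}

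\noindent{\em Proof of Claim.}
Suppose not. By boundary bumping, each neighborhood of $\cC_T$ in $\cC$ contains a continuum $\cL$ that meets $\cC_T$ and is not contained in it. Let $L$ be the union of the bottoms of the gaps in $\cL$; it is a continuum. Since $T$ is not tiled, the bottoms of the gaps in $\cC_T$ fill a proper closed subset of $T$. If the neighborhood is small, then $L$ lies near this subset, while all tops of gaps in $\cL$ are close to $T$. So $L$ contains none of these tops. They are terminal and meet $L$, so each of them contains $L$ properly.

Now let $(S_1,T_1),(S_2,T_2)\in\cL$. We have $S_1\subseteq L\subsetneq T_2$, and $(S_1,T_1)$ is a gap, so $T_1\subseteq T_2$. By symmetry, $T_1=T_2$. Thus $\cL\subseteq\cC_T$, a contradiction. The claim is proved.

\smallskip

Extend $f$ by $\gamma$ over the closed set $\{w\leq\eta\}$, and then over an open neighborhood $\mathcal W$ of $\cZ^+(T)\cup\{w\leq\eta\}$ in $\cG$. By the claim and the cut wire theorem, there is a set $\mathcal P$, clopen in $\cC$, with $\cC_T\subseteq\mathcal P\subseteq\mathcal W$. Let $F\colon\cG\to\Gamma$ be equal to the extension on $\mathcal P$ and to $\gamma$ elsewhere. Then $F$ is continuous, extends $f$, and is constant outside $\cC$. Put
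\[
\Lambda=\{T'\in\cT\colon F\hbox{ is essential on }\cZ^+(T')\}.
\]
We have $T\in\Lambda$. There is $\epsilon>0$ such that $F\circ h$ is homotopic to $F$ whenever $\|h\|<\epsilon$. So $\Lambda$ is invariant under all such $h$.

The set $\Lambda$ is also closed. Indeed, let $T_k\in\Lambda$ converge to $T'$. As $F$ is not constant on $\cZ^+(T_k)$, there are gaps $(S_k,T_k)\in\cC$. A subsequence of them converges to a gap with top $T'$. By Lemma~\ref{L:gaps}(ii) and the invariance of $\Lambda$, we get $T'\in\Lambda$.

Choose $T'\in\Lambda$ with the least value of $\mu$. Either $T'\neq X$ or $T'=T=X$. So $T'$ is graph-trivial, by Lemma~\ref{L:terminal}(i) or by assumption. If $\|h\|<\epsilon$ and $h(T')$ meets $T'$, then $h(T')\subseteq T'$ or $h^{-1}(T')\subseteq T'$. By minimality, $h(T')=T'$. Theorem~\ref{T:Effros} now shows that nearby points of $T'$ are related by small homeomorphisms that preserve $T'$. Since $T'$ is connected, its stabilizer is transitive on it.

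The set $\cZ(T')$ is non-empty because $T'\in\Lambda$. Therefore $\sigma_{T'}$ is defined on all of $T'$. It commutes with the stabilizer, so it is continuous. Thus $\cZ(T')$ is a monotone image of $T'$, and so it is a graph-trivial continuum. The space $\cZ^+(T')$ differs from it by an isolated point. This contradicts $T'\in\Lambda$.
\end{proof}

\subsection{Proofs of Theorem~\ref{T:main} and Corollary~\ref{C:main}}

\begin{proof}[Proof of Theorem~\ref{T:nogap}]
Suppose that $\cZ(T)\neq\emptyset$. By Lemma~\ref{L:gaps}(ii), if $S_k\to S$ in $\cZ(T)$, then there are homeomorphisms of $\cZ^+(T)$ that converge to the identity, fix the point $T$, and send $S$ to $S_k$ for large $k$.

If $T$ is tiled, let $Y=\cZ(T)$. This is a nondegenerate graph-trivial continuum. Its homeomorphism group has open orbits, so it is homogeneous. If $T$ is not tiled, let $Y=\cZ^+(T)$ and $o=T$. By Proposition~\ref{P:untiled}, we are then in case (b) of Proposition~\ref{P:tree}.

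In both cases, Proposition~\ref{P:tree} gives continua $\cK,\cN\subseteq\cZ(T)$ such that $\cN$ guards $\cK$ in $Y$ and $\cK\not\subseteq\cN$. Consider the continua
\[
K=\bigcup\cK\quad\hbox{and}\quad N=\bigcup\cN .
\]
We have $K\neq T$: in the first case because $\cK\neq\cZ(T)$, and in the second case because $T$ is not tiled.

We check that $N$ guards $K$ in $X$. Let $L$ be a continuum that meets $K$ and misses $N$. It cannot contain $T$, so $L\subsetneq T$. By Lemma~\ref{L:gaps}(iii), $\sigma_T(L)$ is a continuum in $Y$. It meets $\cK$ and misses $\cN$. So $\sigma_T(L)\subseteq\cK$, and $L\subseteq K$.

Choose $S\in\cK\setminus\cN$ and $x\in S$. Proposition~\ref{P:key} gives $K'\in\cT$ with $x\in K'\subseteq K$ and $K'\cap N\neq\emptyset$. Since $S$ misses $N$, we get $S\subsetneq K'\subsetneq T$. This is impossible, as $(S,T)$ is a gap.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
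Let $T$ be a proper terminal subcontinuum in case (i), and let $T=X$ in case (ii). By Lemmas~\ref{L:terminal} and~\ref{L:ends}, each member of $\cT$ contained in $T$ is indecomposable and graph-trivial.

We show that every subcontinuum $L$ of $T$ is in $\cT$. The members of $\cT$ that contain $L$ form a compact chain; let $T'\subseteq T$ be the smallest one. Fix $x\in L$, and let $S$ be the largest member of $\cT$ with $x\in S\subseteq L$. Each member of $\cT$ that contains $x$ is comparable with $L$, so it is contained in $S$ or contains $T'$. By Theorem~\ref{T:nogap}, $(S,T')$ is not a gap. Hence $S=L=T'$.

Thus, all subcontinua of $T$ are indecomposable and graph-trivial. A map from a closed subset of $T$ to $S^1$ is therefore null-homotopic on each component. It is then null-homotopic on a clopen neighborhood of each component, and so on its whole domain. Consequently, it extends over $T$. This means that $\dim T\leq1$. Being graph-trivial, $T$ is tree-like.
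\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Suppose that $X$ has a nondegenerate proper terminal subcontinuum $T$, and let $x\in T$. By Theorem~\ref{T:Effros}, there is a closed neighborhood $V$ of $x$ each point of which lies in a continuum $h(T)$, $h\in\Homeo(X)$, of diameter greater than $\diam V$. Each component of $V$ is then contained in some $h(T)$. By Theorem~\ref{T:main}(i), all components of $V$ have dimension at most one, and so $\dim V\leq1$. By homogeneity, $\dim X\leq1$, contrary to the assumption.

Jones's theorem \cite{Jo} implies that a decomposable homogeneous continuum that is not aposyndetic has a nondegenerate proper terminal subcontinuum. So, if $X$ is decomposable, then (a) holds. If $X$ is indecomposable, then it is not aposyndetic, and (b) holds by Theorem~\ref{T:main}(ii). Spheres and the Hilbert cube are examples for (a), and Theorem~\ref{T:exist} gives examples for (b).
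\end{proof}

\begin{thebibliography}{99}

\bibitem{An} R.~D. Anderson, \emph{A characterization of the universal curve and a proof of its homogeneity}, Ann. of Math. 67 (1958), 313--324.

\bibitem{BK} A. Barto\v{s}, W. Kubi\'s, \emph{Hereditarily indecomposable continua as generic mathematical structures}, arXiv:2208.06886.

\bibitem{Bi} R.~H. Bing, \emph{A homogeneous indecomposable plane continuum}, Duke Math. J. 15 (1948), 729--742.

\bibitem{Ca} J.~H. Case, \emph{Another 1-dimensional homogeneous continuum which contains an arc}, Pacific J. Math. 11 (1961), 455--469.

\bibitem{Ch} T.~A. Chapman, \emph{Lectures on Hilbert Cube Manifolds}, CBMS Regional Conference Series 28, Amer. Math. Soc., 1976.

\bibitem{Ef} E.~G. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. 81 (1965), 38--55.

\bibitem{En} R. Engelking, \emph{Theory of Dimensions, Finite and Infinite}, Heldermann, 1995.

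\bibitem{IS} T. Irwin, S. Solecki, \emph{Projective \Fraisse{} limits and the pseudo-arc}, Trans. Amer. Math. Soc. 358 (2006), 3077--3096.

\bibitem{Ja} W. Jakobsche, \emph{Homogeneous cohomology manifolds which are inverse limits}, Fund. Math. 137 (1991), 81--95.

\bibitem{Jo} F.~B. Jones, \emph{On a certain type of homogeneous plane continuum}, Proc. Amer. Math. Soc. 6 (1955), 735--740.

\bibitem{KP} P. Krupski, J.~R. Prajs, \emph{Outlet points and homogeneous continua}, Trans. Amer. Math. Soc. 318 (1990), 123--141.

\bibitem{MT} T. Ma\'ckowiak, E.~D. Tymchatyn, \emph{Continuous mappings on continua II}, Dissertationes Math. 225 (1984).

\bibitem{Mc} M.~C. McCord, \emph{Inverse limit sequences with covering maps}, Trans. Amer. Math. Soc. 114 (1965), 197--209.

\bibitem{Mi} J. Mioduszewski, \emph{Mappings of inverse limits}, Colloq. Math. 10 (1963), 39--44.

\bibitem{Na} S.~B. Nadler, Jr., \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.

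\bibitem{PS1} A. Panagiotopoulos, S. Solecki, \emph{A combinatorial model for the Menger curve}, arXiv:1803.02516.

\bibitem{PS2} A. Panagiotopoulos, S. Solecki, \emph{The generic combinatorial simplex}, arXiv:2001.00908.

\bibitem{Pr} J.~R. Prajs, \emph{Thirty open problems in the theory of homogeneous continua}, in: Open Problems in Topology II, Elsevier, 2007.

\bibitem{R1} J.~T. Rogers, Jr., \emph{Homogeneous hereditarily indecomposable continua are tree-like}, Houston J. Math. 8 (1982), 421--428.

\bibitem{R2} J.~T. Rogers, Jr., \emph{Homogeneous continua}, Topology Proc. 8 (1983), 213--233.

\bibitem{R3} J.~T. Rogers, Jr., \emph{Cell-like decompositions of homogeneous continua}, Proc. Amer. Math. Soc. 87 (1983), 375--377.

\bibitem{R4} J.~T. Rogers, Jr., \emph{Hyperbolic ends and continua}, Michigan Math. J. 34 (1987), 337--347.

\bibitem{R5} J.~T. Rogers, Jr., \emph{Higher dimensional aposyndetic decompositions}, Proc. Amer. Math. Soc. 131 (2003), 3285--3288.

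\end{thebibliography}

\end{document}
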